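\documentclass[12pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{theoremC}{Theorem C}
\numberwithin{equation}{section}

\newcommand{\C}{{\bf C}}
\newcommand{\B}{{\bf B}}
\newcommand{\Sn}{{\bf S}^n}
\newcommand{\D}{{\mathcal D}}
\newcommand{\I}{{\mathcal I}}
\newcommand{\Hh}{{\mathcal H}}
\newcommand{\Mult}{\operatorname{Mult}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\av}[1]{\langle #1\rangle}
\newenvironment{pf}[1]{\par\noindent{\bf Proof of #1:}\par}{\qed\par\medskip}

\title[Pick's theorem for Hardy-Sobolev and Besov spaces]
{Pick's theorem and interpolating sequences for Hardy-Sobolev and Besov spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

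\begin{abstract}
We determine which Hardy-Sobolev and Besov spaces on the unit ball of $\C^n$,
with $1<p<+\infty$, satisfy Pick's interpolation theorem up to a constant.
They are those with $n-sp<1$, the Drury-Arveson space and the Hardy spaces of
the disc. For $n-sp<1$, and in the corresponding weighted range, we also prove
that every function is a quotient of two multipliers, and we characterize the
interpolating sequences.
\end{abstract}
\maketitle

\section{Introduction}

This paper deals with an extension problem for multipliers. Let $X$ be a Banach
space of holomorphic functions on the unit ball $\B^n$ of $\C^n$, with bounded
point evaluations. If $Z\subset\B^n$, let $X|_Z$ be the space of restrictions
to $Z$, with the quotient norm. We write $\Mult(X)$ and $\Mult(X|_Z)$ for the
algebras of pointwise multipliers, with the operator norm. We say that $X$ has
the {\it Pick property} if there is $C>0$ such that, for every $Z$, every
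$a\in\Mult(X|_Z)$ has an extension $\varphi\in\Mult(X)$ with
$$\|\varphi\|_{\Mult(X)}\leq C\|a\|_{\Mult(X|_Z)}.$$
If $X$ is a Hilbert space, the condition $\|a\|_{\Mult(X|_Z)}\leq1$ means that
the Pick matrices of $a$ are positive semidefinite. Thus Pick's theorem says
that $H^2(\B^1)$ has this property with $C=1$.

Let $1<p,q<+\infty$, and let $w$ be a Muckenhoupt $A_p$ weight on the unit
sphere $\Sn$, relative to the surface measure $\sigma$ and the balls
$B(\zeta,t)=\{\eta\in\Sn;\,|1-\zeta\overline\eta|<t\}$. Here
$\zeta\overline\eta$ is the Hermitian product. We put $dW=w\,d\sigma$, and we
write $w\in D_\tau$ if $W(B(\zeta,At))\leq CA^\tau W(B(\zeta,t))$ for all
$A\geq1$. For a function $h$ on $\B^n$, let
$$\|h\|_{p,q}=\left(\int_{\Sn}\left(\int_0^1|h(\rho\zeta)|^q\,
\frac{\rho^{2n-1}d\rho}{1-\rho^2}\right)^{p/q}dW(\zeta)\right)^{1/p}.$$
Let $R$ be the radial derivative, $m>s$ a positive integer, and
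$$Lf(z)=(1-|z|^2)^{m-s}(I+R)^mf(z).$$
The Triebel-Lizorkin space $HF_s^{pq}(w)$ is formed by the holomorphic
functions with $\|Lf\|_{p,q}<+\infty$. It does not depend on $m$. For $q=p$ it
is the Besov space $B_s^p(w)$, and for $q=2$ it is the Hardy-Sobolev space
$H_s^p(w)=(I+R)^{-s}H^p(w)$, see \cite{CaOr}. When $w\equiv1$ we omit it, we
can take $\tau=n$, and we allow any real $s$.

For $p=2$ and $w\equiv1$ much is known. The Dirichlet space has the Pick
property by a theorem of Agler, and so do all the spaces $H_s^2$ with
$n-2s\leq1$, the extreme case being the Drury-Arveson space (see \cite{AgMc}).
These spaces have complete Pick kernels. This gives a commutant lifting theorem
\cite{BaTrVi} which extends that of Sarason \cite{Sa}, and it shows that every
function is a quotient of multipliers \cite{AHMR1}. The proofs depend on
positive definite kernels. For $p\neq2$ and $0\leq n-sp<1$ we know of no
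earlier Pick theorem, even in the disc.

Interpolating sequences have therefore been studied for $p\neq2$ by direct
constructions. Bishop \cite{Bi} and Marshall and Sundberg \cite{MaSu}
characterized them in the Dirichlet space by a separation condition and a
Carleson measure condition, and \cite{AHMR2} extends this to all complete Pick
kernels. For $p\neq2$ the Besov spaces of the disc were treated by B{\o}e
\cite{Bo} when $sp=1$, and by Arcozzi, Blasi and Pau \cite{ArBlPa} when
$0<sp<1$. In the ball, Arcozzi, Rochberg and Sawyer \cite{ArRoSa} considered
$B^p_{n/p}$. They left open the sufficiency of the two conditions for
multiplier interpolation when $2+\frac1{n-1}\leq p\leq2n$. They did prove it
with a tree condition in place of the Carleson condition, so for that space the
question reduces to one about Carleson measures.

After some preliminaries in Section 2, we prove our main result in Section 3.

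\begin{theoremA}
Let $1<p,q<+\infty$, $s>0$ and $w\in A_p\cap D_\tau$, with $\tau-sp<1$. Let
$X=HF_s^{pq}(w)$, and let ${\mathcal N}\subset X$ be a closed subspace
invariant under $\Mult(X)$. The following assertions hold, with a constant $C$
depending only on $X$.

(i) If $T:X\to X/{\mathcal N}$ is a bounded linear operator which commutes with
the multipliers, there is $\varphi\in\Mult(X)$ with
$\|\varphi\|_{\Mult(X)}\leq C\|T\|$ and $Tf=\varphi f+{\mathcal N}$ for all
$f$. In particular, $X$ has the Pick property.

(ii) Every $f\in X$ can be written as $f=\varphi/\psi$, where $\psi$ has no
zeros, $\|\varphi\|_{\Mult(X)}\leq C\|f\|_X$ and
$\|\psi\|_{\Mult(X)}+\|1/\psi\|_X\leq C$.

(iii) The spaces $X$ and $\Mult(X)$ have the same zero sets, and
${\mathcal N}\cap\Mult(X)$ is dense in ${\mathcal N}$.
\end{theoremA}

Section 4 is devoted to interpolating sequences. Let $\kappa(z)$ be the norm of
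the evaluation at $z$ on $X$.

\begin{theoremB}
Let $X$ be as in Theorem A, let $Z=\{z_j\}$ be a sequence of distinct points of
$\B^n$, and put $\mu_j=\kappa(z_j)^{-p}$. The following are equivalent.

(i) $\Mult(X)|_Z=\ell^\infty$.

(ii) $X|_Z=\ell^p(\mu)$.

(iii) There are $c,C>0$ such that
\begin{gather}
\sup_{\|f\|_X\leq1}|f(z_j)-f(z_k)|\geq c\max(\kappa(z_j),\kappa(z_k)),
\qquad j\neq k,\label{sep}\\
\sum_j\mu_j|f(z_j)|^p\leq C\|f\|_X^p,\qquad f\in X.\label{car}
\end{gather}
\end{theoremB}

This covers all the spaces $H^p_s$ and $B^p_s$ with $0\leq n-sp<1$, in every
dimension. It includes the case left open in \cite{ArRoSa}, and its proof does
not use the interpolation theorems quoted above. In Section 5 we show that the
range in Theorem A is sharp, and we settle the endpoint.

\begin{theoremC}
Let $1<p<+\infty$, $s$ real, and $X=H_s^p$ or $X=B_s^p$. Then $X$ has the Pick
property if and only if one of the following holds:

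(i) $n-sp<1$.

(ii) $n-sp=1$ and $p=2$, so that $X$ is the Drury-Arveson space.

(iii) $n=1$ and $X$ is the Hardy space $H^p_0$.
\end{theoremC}

Our starting point is the method of holomorphic potentials, introduced by Cohn
and Verbitsky \cite{CoVe} and extended to weights by Cascante and Ortega
\cite{CaOr} in their work on Carleson measures. If
$\max(0,\tau-sp)<\lambda<1$, the kernel $(1-z\overline\zeta)^{-\lambda}$ has
real part comparable to its modulus. It also decays fast enough for a
Wolff-type potential built from it to have its norm controlled by the energy.
Cascante, F\`abrega and Ortega \cite{CaFaOr} used such potentials to produce
multipliers. We use them to find, for any bounded operator $T$ on $X$, a
function $F$ whose real part dominates both $F$ and $TF$ so strongly that
$TF/F$ is a multiplier.

Some other steps have precedents. The selection of cubes in Theorem
\ref{potential} is similar to one made for the Wolff energy in \cite{JNRT}. The
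extremal problem in Lemma \ref{log} is that of the log-optimal portfolio
\cite{BeCo}. A set-valued fixed point theorem was used to construct majorants
by Kislyakov \cite{Ki}. The use of vector-valued multipliers in Section 4 is
modelled on the argument with rows and columns in \cite{AHMR2} and
\cite{AHMR3}.

We write $A\preceq B$ for $A\leq CB$, and $A\simeq B$ if also $B\preceq A$.
Unless otherwise stated, constants depend only on the dimension, the exponents
and the weight.

\section{Triebel-Lizorkin spaces and dyadic sequences}

In Sections 2 to 4 the hypotheses of Theorem A are in force, and
$X=X^q=HF_s^{pq}(w)$. We take two facts from Section 2 of \cite{CaOr}. First,
if $\alpha>1$ and
$D_\alpha(\zeta)=\{z;\,|1-z\overline\zeta|<\alpha(1-|z|)\}$, then for
holomorphic $f$
\begin{equation}\label{area}
\|Lf\|_{p,q}^p\simeq\int_{\Sn}\left(\int_{D_\alpha(\zeta)}
\frac{|Lf(z)|^q\,dv(z)}{(1-|z|^2)^{n+1}}\right)^{p/q}dW(\zeta),
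\end{equation}
where $dv$ is the volume measure. Second, if $M>0$ and $N$ is large, the
operator
\begin{equation}\label{proj}
P^{N,M}h(z)=\int_{\B^n}h(y)
\frac{(1-|y|^2)^N(1-|z|^2)^M}{|1-z\overline y|^{n+1+N+M}}\,dv(y)
\end{equation}
is bounded for the norm $\|\cdot\|_{p,q}$.

Fix a system of dyadic cubes on $\Sn$ (see \cite{HyKa}). Thus we have
$0<\delta\leq1/2$ and nested finite Borel partitions $\D_k$, $k\geq0$, with
$\D_0=\{\Sn\}$. Each $Q\in\D_k$ has a size $r_Q=\delta^k$ and a center
$\zeta_Q$, with $B(\zeta_Q,cr_Q)\subset Q\subset B(\zeta_Q,Cr_Q)$. Cubes of
different generations are regarded as different, and $P\subset Q$ means that
$P$ is $Q$ or one of its descendants. We denote by $\D^N$ the set of cubes of
generation at most $N$. The boxes
$$\Delta_Q=\{\rho\zeta;\ \zeta\in Q,\ \delta r_Q<1-\rho\leq r_Q\}$$
are relatively compact in $\B^n$ and form a partition of it. We put
$z_Q=(1-r_Q)\zeta_Q$ and $\omega_Q=r_Q^{-sp}W(Q)$. Condition $D_\tau$ gives
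\begin{equation}\label{omega}
\omega_P/\omega_Q\succeq(r_P/r_Q)^{\tau-sp},\qquad P\subset Q.
\end{equation}
The average of $g$ over a set $A$ with respect to $W$ is denoted by $\av g_A$.

For a sequence $b=(b_Q)$ and $1\leq t\leq+\infty$, let
$$\|b\|_{(t)}=\Big\|\Big(\sum_Q(r_Q^{-s}|b_Q|)^t\chi_Q\Big)^{1/t}
\Big\|_{L^p(W)},$$
with a supremum if $t=+\infty$. These norms decrease with $t$, and
$\|b\|_{(p)}^p=\sum_Q\omega_Q|b_Q|^p$. Operations and inequalities between
sequences are understood termwise. We denote by ${\bf e}$ the sequence which is
$1$ at the cube of generation $0$ and vanishes elsewhere. Define
$$(\I b)_Q=\sum_{P\supset Q}b_P,\qquad
(\Hh b)_Q=\sum_{P\supset Q}(r_Q/r_P)^mb_P.$$
Since $m>s$, Young's inequality along the chain of cubes containing a point
gives $\|\Hh b\|_{(q)}\preceq\|b\|_{(q)}$. For $b\geq0$ we also have
$r_Q^m(\I b)_Q\leq(\Hh b)_Q$. The {\it Carleson norm} of a sequence $v\geq0$ is
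$$[v]=\sup\{\|v\,\I b\|_{(q)};\ b\geq0,\ \|b\|_{(q)}\leq1\}.$$
It is monotone and convex. By Fatou's lemma, it is lower semicontinuous under
termwise convergence, and so are the norms $\|\cdot\|_{(t)}$.

Let $(E,|\cdot|)$ be a finite dimensional complex normed space. No constant
below depends on $E$. For a holomorphic map $G:\B^n\to E$, put
$$\beta_Q(G)=r_Q^m\sup_{\Delta_Q}|(I+R)^mG|,\qquad
\|G\|_{X(E)}=\|\beta(G)\|_{(q)},$$
and let $X(E)$ be the space of maps for which this norm is finite.

\begin{lemma}\label{pointwise}
(i) For holomorphic $f:\B^n\to\C$ we have
$\|Lf\|_{p,q}\simeq\|\beta(f)\|_{(q)}$.

(ii) If $G:\B^n\to E$ is holomorphic, $b\geq\beta(G)$ and $0\leq j\leq m$, then
$$r_Q^j|R^jG|\preceq(\I b)_Q^{1-j/m}(\Hh b)_Q^{j/m}\quad\text{on }\Delta_Q.$$
\end{lemma}

\begin{pf}{Lemma \ref{pointwise}}
The inequality $\preceq$ in (i) is immediate. Let $\Delta_Q^*$ be the
neighborhood of $\Delta_Q$ of radius $1$ in the Bergman metric. By the
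sub-mean value property,
$$(r_Q^{-s}\beta_Q(f))^q\preceq\int_{\Delta_Q^*}
\frac{|Lf(z)|^q\,dv(z)}{(1-|z|^2)^{n+1}}.$$
The sets $\Delta_Q^*$ with $\zeta\in Q$ have bounded overlap, and they lie in
$D_\alpha(\zeta)$ for a fixed large $\alpha$. So (\ref{area}) gives the other
inequality.

For (ii) we claim that
$$|(I+R)^jG|\preceq\sum_{P\supset Q}r_P^{-j}b_P\quad\text{on }\Delta_Q,
\qquad 0\leq j\leq m.$$
This is clear for $j=m$. We have
$(I+R)^jG(z)=\int_0^1(I+R)^{j+1}G(tz)\,dt$. If $z\in\Delta_Q$, the point $tz$
only visits the boxes $\Delta_{Q'}$ with $Q'\supset Q$, each one for a set of
$t$ of length $\preceq r_{Q'}$. As
$\sum_{Q\subset Q'\subset P}r_{Q'}\preceq r_P$, the claim follows by descending
induction. It also holds for $R^jG$, which is a linear combination of the
$(I+R)^iG$, $i\leq j$. Finally, we apply H\"older's inequality to
$\sum_{P\supset Q}(r_Q/r_P)^jb_P$.
\end{pf}

From now on $X$ carries the equivalent norm $\|\beta(f)\|_{(q)}$. By the lemma,
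bounded sets of $X$ are normal families, and functions in $X$ grow at most like
a power of $(1-|z|)^{-1}$. The space $X$ is reflexive, since $L$ identifies it
with a closed subspace of a mixed norm space $L^p(L^q)$.

We say that a holomorphic map $\Phi:\B^n\to E$ is {\it $K$-regular} if there is
a sequence $\gamma\geq0$ such that $[\gamma^m]\leq K$ and
$$r_Q^j|R^j\Phi|\leq K\gamma_Q^j\quad\text{on }\Delta_Q,\qquad0\leq j\leq m.$$
For $j=0$ this means that $|\Phi|\leq K$.

\begin{lemma}\label{regular}
Let $\Phi:\B^n\to E$ be $K$-regular.

(i) For every $f\in X$, $\|f\Phi\|_{X(E)}\leq C(K)\|f\|_X$.

(ii) Let $\Theta$ be a holomorphic map from $E$ to another finite dimensional
normed space, with $|\Theta(x)|\leq K'$ for $|x|\leq K+1$. Then
$\Theta\circ\Phi$ is $C(K,K')$-regular.
\end{lemma}

\begin{pf}{Lemma \ref{regular}}
Let $f\neq0$, $b=\beta(f)$ and $\tilde\gamma=(\Hh b/\I b)^{1/m}$. Lemma
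\ref{pointwise} and Leibniz's rule give
$$r_Q^j|R^j(f\Phi)|\preceq K(\I b)_Q(\tilde\gamma_Q+\gamma_Q)^j
\quad\text{on }\Delta_Q.$$
We expand $(I+R)^m$ and use that $r_Q\leq\tilde\gamma_Q$. This yields
$\beta(f\Phi)\preceq K(\Hh b+\gamma^m\I b)$, and (i) follows.

For $j\geq1$, $R^j(\Theta\circ\Phi)$ is a sum of a bounded number of terms
$$D^l\Theta(\Phi)(R^{j_1}\Phi,\dots,R^{j_l}\Phi),\qquad j_1+\dots+j_l=j.$$
Cauchy's estimate on a polydisc shows that the multilinear map $D^l\Theta(x)$
has norm at most $l^lK'$ when $|x|\leq K$. This gives (ii).
\end{pf}

\begin{lemma}\label{dense}
$\Mult(X)$ is dense in $X$.
\end{lemma}

\begin{pf}{Lemma \ref{dense}}
If $f\in X$ and $\rho<1$, the function $f_\rho(z)=f(\rho z)$ is regular, with
$\gamma_Q=r_Q$. So it is a multiplier. Since $\beta(f_\rho)\leq\Hh\beta(f)$,
the $f_\rho$ are bounded in $X$. By reflexivity they tend weakly to $f$ as
$\rho\to1$, and a weakly dense subspace is dense.
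\end{pf}

The next lemma will allow us to change the exponent $q$ in Section 4.

\begin{lemma}\label{split}
Let $1<q_0<q$ and $\varepsilon>0$. Every $f\in X^q$ is a sum $f_0+f_1$ with
$$\|f_0\|_{X^{q_0}}\preceq\varepsilon^{1-q/q_0}\|f\|_{X^q},\qquad
\|f_1\|_{X^{2q}}\preceq\varepsilon^{1/2}\|f\|_{X^q}.$$
\end{lemma}

\begin{pf}{Lemma \ref{split}}
Let $A(\zeta)$ be the inner $L^q$ norm in the definition of $\|Lf\|_{p,q}$. Let
$\Omega_0=\{\rho\zeta;\,|Lf(\rho\zeta)|>\varepsilon A(\zeta)\}$, and let
$\Omega_1$ be its complement. Integrating on each radius we get
$$\|\chi_{\Omega_0}Lf\|_{p,q_0}\leq\varepsilon^{1-q/q_0}\|Lf\|_{p,q},\qquad
\|\chi_{\Omega_1}Lf\|_{p,2q}\leq\varepsilon^{1/2}\|Lf\|_{p,q}.$$
For $N$ large define $f_i$ by
$$(I+R)^mf_i(z)=c_N\int_{\Omega_i}(I+R)^mf(y)
\frac{(1-|y|^2)^N}{(1-z\overline y)^{n+1+N}}\,dv(y),$$
where $c_N$ is the constant in the Bergman reproducing formula. Then
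$f=f_0+f_1$ and $|Lf_i|\preceq P^{N-m+s,\,m-s}(\chi_{\Omega_i}|Lf|)$. We
conclude by the boundedness of (\ref{proj}).
\end{pf}

\section{Holomorphic potentials and the Pick property}

We first majorize $\I b$ by a dyadic Wolff potential. The estimate in the
following lemma is a form of Wolff's inequality \cite{HeWo}.

\begin{lemma}\label{wolff}
Let $b\geq0$ be supported in $\D^N$. There are sequences $u,\nu\geq0$,
supported in $\D^N$, such that $\I u\geq\I b$,
$\|u\|_{(p)}\preceq\|b\|_{(\infty)}$, and
\begin{equation}\label{kkt}
\omega_Qu_Q^{p-1}=M_Q:=\sum_{P\subset Q}\nu_P.
\end{equation}
\end{lemma}

\begin{pf}{Lemma \ref{wolff}}
Let $u$ minimize $\frac1p\sum\omega_Q|u_Q|^p$ among the real sequences on
$\D^N$ with $\I u\geq\I b$. The constraints are affine, so there are Lagrange
multipliers $\nu_P\geq0$, which vanish unless $(\I u)_P=(\I b)_P$, such that
$\omega_Q|u_Q|^{p-1}\operatorname{sgn}u_Q=M_Q$. Hence $u\geq0$, (\ref{kkt})
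holds, and
$$\|u\|_{(p)}^p=\sum_Qu_QM_Q=\sum_P\nu_P(\I u)_P=\sum_P\nu_P(\I b)_P
=\sum_Qb_QM_Q.$$

We define stopping cubes, starting from $\Sn$. The stopping children of $S$ are
the maximal $P\subset S$ with $M_P/W(P)>2M_S/W(S)$. Their total measure is at
most $W(S)/2$. Let $g=\sup_Qr_Q^{-s}b_Q\chi_Q$. The dyadic maximal theorem
gives
$$\sum_S\av g_S^p\,W(S)\preceq\|g\|_{L^p(W)}^p=\|b\|_{(\infty)}^p,$$
where $S$ runs over the stopping cubes. If $S$ is the smallest stopping cube
containing $Q$, then
$$b_QM_Q\leq2\frac{M_S}{W(S)}\,r_Q^s\int_Qg\,dW.$$
Since $s>0$, summing over the generations and using H\"older's inequality we
obtain
$$\sum_Qb_QM_Q\preceq\sum_Sr_S^sM_S\av g_S\preceq
\Big(\sum_S\omega_S^{1-p'}M_S^{p'}\Big)^{1/p'}\|b\|_{(\infty)}.$$
As $\omega_S^{1-p'}M_S^{p'}=\omega_Su_S^p$, the right side is at most
$\|u\|_{(p)}^{p-1}\|b\|_{(\infty)}$.
\end{pf}

We now construct the holomorphic potential. In \cite{CoVe} and \cite{CaOr}
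there is one formula for $p<2$ and another for $p\geq2$. By keeping only some
of the cubes we can use the same one for all $p$. For holomorphic $F$ we write
$$U_Q(F)=\inf_{\Delta_Q}\re F.$$

\begin{theorem}\label{potential}
Let $b\geq0$ and $\|b\|_{(\infty)}<+\infty$. There are a sequence $u\geq0$ and
a holomorphic function $F$ such that
$$\I b\leq\I u,\qquad\I b\leq U(F),\qquad
\|u\|_{(p)}+\|\beta(F)\|_{(1)}\preceq\|b\|_{(\infty)}.$$
In particular, $\|F\|_{X^q}\preceq\|b\|_{(\infty)}$ for every $q$.
\end{theorem}

\begin{pf}{Theorem \ref{potential}}
We may assume that $b\neq0$ has finite support. The general case follows by
truncating $b$, extracting convergent subsequences and using Fatou's lemma. Let
$u$ be given by Lemma \ref{wolff}. Fix $d$, $\lambda$ and $\varepsilon>0$ with
$$0<d<\lambda<1,\qquad\tau-sp+\varepsilon(p-1)\leq d.$$
We call a cube $P$ {\it good} if $u_P>0$ and
$r_P^{-\varepsilon}u_P\geq r_Q^{-\varepsilon}u_Q$ for all $Q\supset P$. We will
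show that a fixed multiple of
$$F(z)=\sum_{P\text{ good}}u_P\frac{r_P^\lambda}{(1-z\overline{z_P})^\lambda}$$
has the required properties.

We begin with the lower bound. For any $Q$, the maximum of
$r_P^{-\varepsilon}u_P$ over $P\supset Q$ is attained at a good cube $P$, and
then $u_Q\leq(r_Q/r_P)^\varepsilon u_P$. Summing a geometric series, we get
$$(\I u)_Q\preceq\sum_{P\supset Q,\ P\text{ good}}u_P.$$
The real part of each term of $F$ is at least $\cos(\lambda\pi/2)$ times its
modulus. Moreover, $|1-z\overline{z_P}|\preceq r_P$ if $z\in\Delta_Q$ and
$Q\subset P$. Hence $U(F)\succeq\I u\geq\I b$.

Next we count the good cubes. If $P\subset Q$ and $P$ is good, (\ref{omega})
and (\ref{kkt}) give
$$\frac{M_P}{M_Q}=\frac{\omega_P}{\omega_Q}\left(\frac{u_P}{u_Q}\right)^{p-1}
\succeq\left(\frac{r_P}{r_Q}\right)^d.$$
The sum of the $M_P$ over the cubes $P\subset Q$ of one generation is at most
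$M_Q$. A ball meets a bounded number of cubes of size comparable to its radius.
Therefore
\begin{equation}\label{count}
\#\{P\text{ good};\ r_P=r,\ \zeta_P\in B(\eta,t)\}\preceq(t/r)^d,
\qquad r\leq t\leq4.
\end{equation}

We turn to the norm of $F$. If $z\in\Delta_Q$ and $\zeta\in Q$, then
$|1-z\overline{z_P}|\simeq r_Q+r_P+|1-\zeta\overline{\zeta_P}|$. Since $m>s$,
\begin{align*}
\sum_{Q\ni\zeta}r_Q^{-s}\beta_Q(F)
&\preceq\sum_{P\text{ good}}\sum_{Q\ni\zeta}
\frac{u_Pr_P^\lambda r_Q^{m-s}}
{(r_Q+r_P+|1-\zeta\overline{\zeta_P}|)^{\lambda+m}}\\
&\preceq\sum_{P\text{ good}}
\frac{u_Pr_P^\lambda}{(r_P+|1-\zeta\overline{\zeta_P}|)^{\lambda+s}}
\preceq\sum_{k\geq0}2^{-k(\lambda+s)}g_k(\zeta).
\end{align*}
Here $g_k=\sum_Pu_Pr_P^{-s}\chi_{B_{P,k}}$ and $B_{P,k}=B(\zeta_P,2^kr_P)$. In
this sum and in the following ones, $P$ runs over the good cubes with
$2^kr_P\leq4$.

We claim that for every ball $B=B(\eta,t)$,
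\begin{equation}\label{packing}
\sum_{\zeta_P\in B,\ 2^kr_P\leq t}W(B_{P,k})\preceq(k+1)2^{kd}\,W(B).
\end{equation}
We may assume that $t\leq4$. Consider the cubes in the sum which have a given
size $r$, and put $y=2^kr/t\leq1$. By (\ref{count}), each point lies in at most
$C2^{kd}$ of their balls $B_{P,k}$. The union $V$ of these balls is contained
in $B(\eta,4t)$, and again by (\ref{count}),
$$\sigma(V)\preceq(t/r)^d(yt)^n\simeq2^{kd}y^{n-d}\sigma(B).$$
Since $w\in A_\infty$, there is $\alpha>0$ such that
$W(V)\preceq\min(1,2^{kd}y^{n-d})^\alpha\,W(B)$. Now $y$ runs over a geometric
progression and $n>d$, so these factors have sum $\preceq k+1$. This proves
(\ref{packing}).

Condition (\ref{packing}) gives the Carleson embedding
$$\sum_PW(B_{P,k})\av h_{B_{P,k}}^{p'}\preceq
(k+1)2^{kd}\|h\|_{L^{p'}(W)}^{p'},\qquad h\geq0.$$
Indeed, the weak type $(1,1)$ estimate follows from Vitali's lemma, and one
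interpolates with $L^\infty$. If $\|h\|_{L^{p'}(W)}\leq1$, H\"older's
inequality and $D_\tau$ then give
\begin{align*}
\int_{\Sn}g_kh\,dW&\preceq\Big(\sum_Pu_P^pr_P^{-sp}W(B_{P,k})\Big)^{1/p}
\big((k+1)2^{kd}\big)^{1/p'}\\
&\preceq(k+1)2^{k(\tau/p+d/p')}\|u\|_{(p)}.
\end{align*}
Since $\tau/p+d/p'\leq s+d$, we conclude that
$$\|\beta(F)\|_{(1)}\preceq\sum_{k\geq0}(k+1)2^{-k(\lambda-d)}\|u\|_{(p)}
\preceq\|b\|_{(\infty)},$$
as required.
\end{pf}

The second ingredient says that any sequence of finite norm has finite Carleson
norm after division by a suitable potential.

\begin{lemma}\label{log}
Let $v\geq0$ and $\|v\|_{(q)}\leq1$. There is a sequence $u\geq{\bf e}$ with
$\|u\|_{(p)}\preceq1$ and $[v/\I u]\preceq1$.
\end{lemma}

\begin{pf}{Lemma \ref{log}}
As before, a limit argument allows us to assume that $v\neq0$ is supported in
$\D^N$. Let
$$A=\Big(\sum_Q(r_Q^{-s}v_Q)^q\chi_Q\Big)^{1/q},\qquad d\nu=A^p\,dW,$$
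so that $\nu(\Sn)\leq1$. For a sequence $x\geq0$, put
$Jx=\sum_{Q\in\D^N}x_Q\chi_Q$. Choose $x$ which maximizes $\int\log Jx\,d\nu$
on the compact set of nonnegative sequences on $\D^N$ with $\|x\|_{(p)}\leq1$.
This integral is a finite sum. Its maximum is finite, so $Jx>0$ $\nu$-a.e.

Let $b$ be another sequence in that set. For $0<t<1$ the sequence
$x_t=((1-t)x^p+tb^p)^{1/p}$ is also in the set, and Minkowski's inequality
gives $(Jx_t)^p\geq(1-t)(Jx)^p+t(Jb)^p$. Hence
$$\int_{\Sn}\log\big(1-t+t(Jb/Jx)^p\big)\,d\nu\leq0.$$
Differentiating at $t=0$ and using homogeneity, we get
\begin{equation}\label{hardy}
\int_{\Sn}(Jb/Jx)^p\,d\nu\leq\|b\|_{(p)}^p\qquad\text{for all }b\geq0.
\end{equation}

Let $y=x+{\bf e}$ and
$$u_Q=\frac1{W(Q)}\sum_{P\subset Q}y_PW(P).$$
By Jensen's inequality, the part of $u$ which comes from the cubes $P$ lying
$j$ generations below $Q$ has norm $\|\cdot\|_{(p)}$ at most
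$\delta^{js}\|y\|_{(p)}$. Thus $\|u\|_{(p)}\preceq1$. We also have $u\geq y$,
and hence $\av{Jy}_Q\leq(\I u)_Q$. For $Q\in\D^N$ it follows that
$$\frac{(\I b)_Q}{(\I u)_Q}\leq(\I b)_Q\av{1/Jy}_Q\leq\av h_Q,
\qquad h=\frac{Jb}{Jy}.$$
We apply the Fefferman-Stein inequality for the dyadic maximal operator of $W$
to the functions $r_Q^{-s}v_Qh\chi_Q$. Together with (\ref{hardy}), it gives
$$\|v\,\I b/\I u\|_{(q)}\preceq\|Ah\|_{L^p(W)}\leq\|b\|_{(p)}.$$
Finally, for any $b\geq0$ with $\|b\|_{(q)}\leq1$, Theorem \ref{potential}
provides $\tilde b\geq0$ with $\I b\leq\I\tilde b$ and
$\|\tilde b\|_{(p)}\preceq1$. The last estimate for $\tilde b$ shows that
$[v/\I u]\preceq1$.
\end{pf}

We can now prove the result from which Theorems A and B will be deduced.

\begin{theorem}\label{fixed}
Let ${\mathcal G}\subset X\times X(E)$ be closed and convex. Assume that for
each $F$ with $\|F\|_X\leq1$ there is $G$ with $\|G\|_{X(E)}\leq1$ and
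$(F,G)\in{\mathcal G}$. Then there is $(F,G)\in{\mathcal G}$ such that
$\|F\|_X\leq1$, $\re F>0$, and the maps
$$\frac G{F+t},\qquad\frac{1+t}{F+t},\qquad t\geq0,$$
are $C$-regular. The constant $C$ depends only on $X$.
\end{theorem}

\begin{pf}{Theorem \ref{fixed}}
Let ${\mathcal K}$ be the set of $(F,G)\in{\mathcal G}$ with both norms at most
$1$. It is nonempty, convex and, by reflexivity, weakly sequentially compact. A
weakly convergent sequence converges locally uniformly. So ${\mathcal K}$ is
compact for the topology of locally uniform convergence, which is the one we
use in this proof.

Given $(F,G)\in{\mathcal K}$, put $b=\beta(F)+\beta(G)+{\bf e}$. Let
$\Gamma(F,G)$ be the set of $(F_1,G_1)\in{\mathcal K}$ such that
\begin{equation}\label{dominate}
\I b\leq C_0U(F_1),\qquad[\Hh b/U(F_1)]\leq C_0.
\end{equation}

We first check that $\Gamma(F,G)$ is nonempty if $C_0$ is large enough,
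depending only on $X$. We have $\|b\|_{(q)}+\|\Hh b\|_{(q)}\preceq1$. Lemma
\ref{log} gives $u$ with $\|u\|_{(p)}\preceq1$ and $[\Hh b/\I u]\preceq1$.
Since $\|b+u\|_{(\infty)}\preceq1$, Theorem \ref{potential} gives $F_0$ with
$U(F_0)\geq\I b+\I u$ and $\|F_0\|_X\leq C_1$. Then $F_1=F_0/C_1$ satisfies
(\ref{dominate}), and the hypothesis provides $G_1$.

The set $\Gamma(F,G)$ is convex. Indeed, $U_Q$ is concave, so $1/U_Q$ is convex
where $U_Q>0$, and $[\,\cdot\,]$ is monotone and convex. The graph of $\Gamma$
is closed, because each $\beta_Q$ and each $U_Q$ is continuous,
(\ref{dominate}) forces $U(F_1)\geq1/C_0$, and $[\,\cdot\,]$ is lower
semicontinuous.

The theorem of Fan \cite{Fa} and Glicksberg \cite{Gl} states that a set-valued
self-map of a nonempty compact convex subset of a Hausdorff locally convex
space has a fixed point, provided that it has closed graph and nonempty convex
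values. So there is $(F,G)\in{\mathcal K}$ for which (\ref{dominate}) holds
with $F_1=F$.

Put $U=U(F)$ and $\gamma=(\Hh b/U)^{1/m}$. Then $[\gamma^m]\leq C_0$ and
$1\leq\I b\leq C_0U$. By Lemma \ref{pointwise}, each of the functions $H=G$,
$H=F+t$ and $H=1+t$ satisfies
$$r_Q^j|R^jH|\preceq(U_Q+t)\gamma_Q^j\quad\text{on }\Delta_Q,
\qquad0\leq j\leq m.$$
Since $|F+t|\geq U_Q+t$ on $\Delta_Q$, the chain rule gives
$r_Q^j|R^j(F+t)^{-1}|\preceq\gamma_Q^j/(U_Q+t)$ there. Leibniz's rule finishes
the proof.
\end{pf}

\begin{pf}{Theorem A}
For (i) we may assume that $\|T\|=1/2$. We apply Theorem \ref{fixed} with
$E=\C$ and ${\mathcal G}=\{(F,G);\,TF=G+{\mathcal N}\}$. By Lemma
\ref{regular}, $1/F$ and $\varphi=G/F$ are multipliers of norm at most $C$.
Hence
$$T1=\frac1F\,TF=\varphi+{\mathcal N}.$$
It follows that $Tf=\varphi f+{\mathcal N}$ for $f\in\Mult(X)$, and by Lemma
\ref{dense} for all $f\in X$. The Pick property is the case where
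${\mathcal N}=\{f;\,f|_Z=0\}$ and $Tf=a\,f|_Z$.

For (ii) let $\|f\|_X=1$, and apply Theorem \ref{fixed} to
${\mathcal G}=X\times\{f\}$. We take $\varphi=f/F$ and $\psi=1/F$.

The multiplier $\varphi$ has the same zeros as $f$. If $f\in{\mathcal N}$, then
$\varphi=\psi f\in{\mathcal N}$. If $F_k$ are multipliers tending to $F$ in
$X$, the functions $\varphi F_k\in{\mathcal N}\cap\Mult(X)$ tend to $f$. This
proves (iii).
\end{pf}

\section{Interpolating sequences}

We write $\I b(z)=(\I b)_Q$ for $z\in\Delta_Q$. Given $Z\subset\B^n$, let
$\Lambda_Z$ be the space of functions $x$ on $Z$ for which
$$\|x\|_{\Lambda_Z}=\inf\{\|b\|_{(p)};\ b\geq0,\ |x|\leq\I b\text{ on }Z\}$$
is finite. It does not depend on $q$. Lemma \ref{pointwise} and Theorem
\ref{potential} give the following two properties, for every $q$.

(a) If $f\in X^q$, then $\|f|_Z\|_{\Lambda_Z}\preceq\|f\|_{X^q}$.

(b) If $x\in\Lambda_Z$, there is $F\in X^q$ with $|x|\leq|F|$ on $Z$ and
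$\|F\|_{X^q}\preceq\|x\|_{\Lambda_Z}$.

\noindent When $Z$ is a single point, they show that
\begin{equation}\label{kappa}
\kappa(z)\simeq\sup_{\|b\|_{(p)}\leq1}|\I b(z)|
=\Big(\sum_{P\supset Q}\omega_P^{1-p'}\Big)^{1/p'},\qquad z\in\Delta_Q.
\end{equation}
If $Z=\{z_j\}$, choose $b^j\geq0$ with $\I b^j(z_j)=1$ and
$\|b^j\|_{(p)}^p\preceq\mu_j$. Taking $b=\sup_j|x_j|b^j$, we see that
\begin{equation}\label{lower}
\|x\|_{\Lambda_Z}\preceq\|x\|_{\ell^p(\mu)}.
\end{equation}
By (a) and (b), the reverse inequality is equivalent to (\ref{car}). In
particular, (\ref{car}) does not depend on $q$.

We say that $Z$ is {\it free} for $X^q$, with constant $K$, if every
$x\in\Lambda_Z$ is the restriction of some $f$ with
$\|f\|_{X^q}\leq K\|x\|_{\Lambda_Z}$.

\begin{lemma}\label{free}
Let $Z=\{z_j\}$ be a sequence of distinct points.

(i) If $Z$ is free for $X^q$ with constant $K$, and $1<q_0<+\infty$, then it is
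free for $X^{q_0}$, with a constant which depends on $Z$ only through $K$.

(ii) $Z$ is free for $X$ if and only if $\Mult(X)|_Z=\ell^\infty$.

(iii) Condition (\ref{sep}) holds if and only if the two-point subsets of $Z$
are free for $X$ with a common constant.
\end{lemma}

\begin{pf}{Lemma \ref{free}}
Assertion (i) is trivial if $q_0\geq q$. If $q_0<q$, we interpolate $x$ by
$f\in X^q$ and apply Lemma \ref{split}. By (a) for the exponent $2q$, we have
$\|x-f_0|_Z\|_{\Lambda_Z}\leq\frac12\|x\|_{\Lambda_Z}$ if $\varepsilon$ is
small in terms of $K$. We iterate and add the resulting series.

If $Z$ is free, then $X|_Z=\Lambda_Z$. Every bounded sequence multiplies this
space, so it extends to a multiplier of $X$ by Theorem A. Conversely, suppose
that $\Mult(X)|_Z=\ell^\infty$. By the open mapping theorem, sequences bounded
by $1$ are interpolated by multipliers of norm at most some $K$. Given $x$, let
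$F$ be as in (b), and choose such a multiplier $\varphi$ with $\varphi F=x$ on
$Z$. This shows that $Z$ is free with constant $CK$, and proves (ii).

If $\{z_j,z_k\}$ is free with constant $K$, then by (\ref{lower}) there is
$e\in X$ with
\begin{equation}\label{two}
e(z_j)=1,\qquad e(z_k)=0,\qquad\|e\|_X\preceq K/\kappa(z_j).
\end{equation}
By symmetry, (\ref{sep}) follows. Conversely, put
$t=\max(\kappa(z_j),\kappa(z_k))$, and let $\|f\|_X\leq1$ with
$|f(z_j)-f(z_k)|\geq ct/2$. We apply Theorem \ref{fixed} to $X\times\{f\}$.
Since $|f(z_k)|\leq t$, the function
$$\frac{f-f(z_k)}{F+t}$$
is a multiplier of bounded norm. It vanishes at $z_k$, and its modulus at $z_j$
is at least $c/4$. So bounded data on two-point subsets are interpolated by
multipliers with a uniform bound, and the proof of (ii) applies.
\end{pf}

\begin{pf}{Theorem B}
Condition (ii) implies (i) by the Pick property. Conditions (i) and (iii)
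together give $X|_Z=\Lambda_Z=\ell^p(\mu)$. So it is enough to prove that (i)
and (iii) are equivalent. By Lemma \ref{free} neither of them depends on $q$,
and we assume that $q=p$. In what follows $J$ is a finite set of indices.
Constants may depend on $Z$, but not on $J$.

Suppose that (iii) holds. We claim that if $e_j\in X$, $j\in J$, satisfy
\begin{equation}\label{ej}
e_j(z_j)=1,\qquad\|e_j\|_X^p\preceq\mu_j,
\end{equation}
then there is a $C$-regular map $\Psi=(\psi_j):\B^n\to\ell^p(J)$ such that
$\psi_j(z_j)=1$ and $\psi_j$ vanishes wherever $e_j$ does. Indeed, the operator
$Tf=(f(z_j)e_j)_{j\in J}$ satisfies
$$\|Tf\|_{X(\ell^p(J))}^p\leq\sum_{j\in J}|f(z_j)|^p\|e_j\|_X^p
\preceq\|f\|_X^p,$$
by (\ref{car}). We apply Theorem \ref{fixed} to the graph of a small multiple
of $T$, and we take $\Psi=TF/F$, that is, $\psi_j=F(z_j)e_j/F$.

Fix an integer $N\geq p$, and let $k\in J$. By (\ref{two}), we can apply the
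claim to $J\setminus\{k\}$ with functions $e_j$ which vanish at $z_k$. Put
$$\theta_k=\prod_{j\in J\setminus\{k\}}(1-\psi_j^N).$$
Then $\theta_k(z_k)=1$, and $\theta_k(z_j)=0$ for the other $j\in J$. Since
$|\prod_j(1-x_j^N)|\leq\exp\|x\|_{\ell^p}^N$, Lemma \ref{regular} shows that
$\|\theta_k\|_{\Mult(X)}\preceq1$.

Multiplying $\theta_k$ by an extremal function for the evaluation at $z_k$, we
obtain a new family which satisfies (\ref{ej}) and $e_k(z_j)=0$ for $j\neq k$
in $J$. Let $\Psi$ be given by the claim for this family. If $|a_k|\leq1$, then
$|\sum_ka_kx_k^N|\leq\|x\|_{\ell^p}^N$. By Lemma \ref{regular},
$$\varphi_J=\sum_{k\in J}a_k\psi_k^N$$
is a multiplier of bounded norm, and $\varphi_J(z_k)=a_k$ for $k\in J$. As $J$
increases, a subsequence converges locally uniformly. The limit is a multiplier
by Fatou's lemma, and (i) follows.

Suppose now that (i) holds. Then the two-point subsets of $Z$ are free with a
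common constant, so (\ref{sep}) holds. For each $\epsilon\in\{-1,1\}^J$ choose
a multiplier $\varphi_\epsilon$ of bounded norm with
$\varphi_\epsilon(z_j)=\epsilon_j$, $j\in J$. Let ${\mathbb E}$ denote the
average over $\epsilon$, and put
$$\psi_j={\mathbb E}(\epsilon_j\varphi_\epsilon),\qquad
\Psi=(\psi_j):\B^n\to\ell^2(J).$$
Then $\psi_j(z_j)=1$. Khinchin's inequality in $L^{p'}$ and duality give
$$\Big(\sum_j|{\mathbb E}(\epsilon_jh)|^2\Big)^{p/2}\preceq{\mathbb E}|h|^p$$
for any function $h$ of $\epsilon$. Hence
$\beta_Q(f\Psi)^p\preceq{\mathbb E}\,\beta_Q(f\varphi_\epsilon)^p$, and the
operator $f\mapsto f\Psi$ from $X$ to $X(\ell^2(J))$ has bounded norm. Theorem
\ref{fixed}, applied to the graph of a small multiple of this operator, shows
that $\Psi$ is $C$-regular.

Since $\|(x_j^2)\|_{\ell^p}\leq\|x\|_{\ell^2}^2$, the map $(\psi_j^2)$ is
$C$-regular with values in $\ell^p(J)$. Using Lemmas \ref{pointwise} and
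\ref{regular}, we obtain
$$\sum_{j\in J}\mu_j|f(z_j)|^p\preceq\sum_{j\in J}\|L(f\psi_j^2)\|_{p,p}^p
\preceq\|(f\psi_j^2)_j\|_{X(\ell^p(J))}^p\preceq\|f\|_X^p.$$
This is (\ref{car}).
\end{pf}

{\bf Remark:} Let $w\equiv1$. By (\ref{kappa}),
$\mu_j\simeq(1-|z_j|)^{n-sp}$ if $0<n-sp<1$, and
$\mu_j\simeq(\log\frac2{1-|z_j|})^{1-p}$ if $n=sp$. For $X=B^p_{n/p}$, the
separation condition of \cite{ArRoSa} is
$\varrho(0,z_j)\leq C\varrho(z_j,z_k)$, $j\neq k$, where $\varrho$ is the
Bergman distance. Let us check that, together with (\ref{car}), it implies
(\ref{sep}). By (\ref{car}), $Z$ has no accumulation point in $\B^n$. So
$\varrho(z_j,z_k)\succeq l$, where $l$ is the larger of
$\log\frac2{1-|z_j|}$ and $\log\frac2{1-|z_k|}$. The function
$f(z)=\log(1-z\overline{z_k})-\log(1-z\overline{z_j})$ satisfies
$\|f\|_X^p\preceq l$, by Proposition 1.4.10 of \cite{Ru}, and
$$f(z_j)-f(z_k)=\log\frac{|1-z_j\overline{z_k}|^2}{(1-|z_j|^2)(1-|z_k|^2)}
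\simeq\varrho(z_j,z_k)\succeq l.$$
This gives (\ref{sep}). Thus the two conditions of \cite{ArRoSa} are sufficient
for multiplier interpolation for all $1<p<+\infty$.

\section{The range $n-sp\geq1$}

In this section $w\equiv1$. We begin with spaces on the disc, and integrals
without indication are taken with respect to the normalized measure on the
circle. We use the classical Littlewood-Paley description of $B_0^p(\B^1)$ in
the following form. Let $\chi$ be smooth, supported in $[1/2,2]$ and equal to
$1$ on $[2/3,4/3]$, and put $V_jf=\sum_k\chi(4^{-j}k)\widehat f(k)z^k$. Then
\begin{equation}\label{lp}
\sum_{j\geq1}\|V_jf\|_{L^p}^p\preceq\|f\|_{B_0^p}^p,\qquad
\Big\|\sum_{j\geq1}a_jz^{4^j}\Big\|_{B_0^p}^p\simeq\sum_{j\geq1}|a_j|^p.
\end{equation}

Cases (i) and (ii) below reflect the known fact that these spaces have zero
sets which violate the Blaschke condition (see \cite{GiPe} for (ii)). In case
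(iii) the space is contained in $H^p$, and a different obstruction is needed.

\begin{proposition}\label{disc}
The following spaces $Y$ on $\B^1$ do not have the Pick property.

(i) $H_t^p$ and $B_t^p$, for $t<0$ and $1<p<+\infty$.

(ii) $B_0^p$, for $2<p<+\infty$.

(iii) $B_0^p$, for $1<p<2$.
\end{proposition}

\begin{pf}{Proposition \ref{disc}}
Assume that $Y$ has the Pick property. Let $f$ be a polynomial with $f(0)=1$,
and let $Z$ consist of $0$ and the zeros of $f$ in the disc. For $g\in Y$ we
have $\chi_{\{0\}}g=g(0)f$ on $Z$. So $\chi_{\{0\}}$ is a multiplier of $Y|_Z$
of norm $\preceq\|f\|_Y$. Hence there is a holomorphic function $\varphi$ on
the disc with
\begin{equation}\label{zeros}
\varphi(0)=1,\qquad\varphi=0\text{ where }f=0,\qquad
\|\varphi\|_\infty+\|\varphi\|_Y\preceq\|f\|_Y.
\end{equation}
We will also use that, for a nonconstant polynomial $g$, the zeros of
$1-\eta g$ are simple for all but finitely many $\eta$ in the circle.

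Let $g=a\sum_{j=1}^Jz^{4^j}$, with $a=1$ in case (i) and $a=J^{-1/p}$ in case
(ii). Then $\|g\|_Y\preceq1$, by the estimate $\|z^k\|_Y\preceq k^t$ or by
(\ref{lp}). On the other hand $\|g\|_{L^2}\to\infty$ as $J\to\infty$, and
$\|g\|_{L^4}^4\leq2\|g\|_{L^2}^4$. The Paley-Zygmund inequality gives
$\int\log^+|g|\to\infty$. The average of $\int\log|1-\eta g|$ over $|\eta|=1$
is $\int\log^+|g|$. So we can choose $\eta$ such that $f=1-\eta g$ has simple
zeros and $\int\log|f|\geq\int\log^+|g|$. Jensen's formula for $f$ and for the
function $\varphi$ in (\ref{zeros}) gives
$$\int\log^+|g|\leq\sum_{f(z)=0,\ |z|<1}\log\frac1{|z|}
\leq\log\|\varphi\|_\infty\leq C.$$
This is false for large $J$.

We turn to (iii). Let $A>0$, $J\geq4A^2$, $a=A/\sqrt J$, and consider the Riesz
products
$$\Pi_j(e^{i\theta})=\prod_{l=1}^j(1+a\cos4^l\theta),\qquad\Pi_0=1,
\qquad\Pi=\Pi_J.$$
If $P_l$ are trigonometric polynomials of degree at most $2$, the mean of
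$\prod_lP_l(4^l\theta)$ is the product of their means. For $|x|\leq1/2$ we have
$$(1+x)^{1/p'}\leq1+x/p'-cx^2,\qquad(1+x)^{p'}\leq1+p'x+Cx^2.$$
It follows that
\begin{equation}\label{riesz}
\int\Pi=1,\qquad\int\Pi^{1/p'}\leq e^{-cA^2/2},\qquad
\|\Pi_j\|_{L^{p'}}\leq e^{CA^2}\quad(j\leq J).
\end{equation}

Choose a polynomial $h$ with $2+\Pi^{1/p}\leq|h|\leq3+\Pi^{1/p}$ on the circle.
It is enough to approximate $\frac52+\Pi^{1/p}$ by a trigonometric polynomial
and to multiply it by a power of $z$. Then $\|h\|_{L^p}\leq4$. Let
$f_k=1-\eta_kz^kh$, where $|\eta_k|=1$ and the zeros of $f_k$ are simple. We
compute the norm of $Y$ with $m=1$. Since $(I+R)(z^kh)=kz^kh+z^k(I+R)h$, and
$k^p\int_0^1\rho^{kp}(1-\rho)^{p-1}d\rho\preceq1$, we get
$$\limsup_{k\to\infty}\|f_k\|_Y\preceq1+\|h\|_{L^p}\preceq1.$$

Let $\varphi_k$ be given by (\ref{zeros}) for $f_k$, with $k$ large. The
function $\varphi_kh/f_k$ is holomorphic in the disc, and $|f_k|\geq|h|/2$ on
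the circle. By the maximum principle,
$|\varphi_kh/f_k|\leq2\|\varphi_k\|_\infty$. We have $f_k\to1$ locally
uniformly in the disc. So a subsequence of $\varphi_k$ converges to a bounded
function $\varphi$ with
$$\varphi(0)=1,\qquad\|\varphi\|_Y\preceq1,\qquad\|\varphi h\|_\infty\preceq1,$$
where the constants do not depend on $A$ or $J$. In particular
$|\varphi|\preceq\Pi^{-1/p}$ a.e.\ on the circle, and (\ref{riesz}) gives
\begin{equation}\label{small}
\Big|\int\varphi\,\Pi\Big|\preceq e^{-cA^2/2}.
\end{equation}

On the other hand, $\Pi-1=\sum_{j=1}^Ja\,\Pi_{j-1}\cos4^j\theta$. The
frequencies of the $j$th term have modulus between $\frac23\,4^j$ and
$\frac43\,4^j$. By (\ref{lp}), (\ref{riesz}) and H\"older's inequality,
$$\Big|\int\varphi\,\Pi-1\Big|\leq
a\sum_{j=1}^J\|V_j\varphi\|_{L^p}\|\Pi_{j-1}\|_{L^{p'}}
\preceq Ae^{CA^2}J^{1/p'-1/2}.$$
Since $p'>2$, this contradicts (\ref{small}) if we take first $A$ and then $J$
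large.
\end{pf}

\begin{pf}{Theorem C}
If $n-sp<1$, then $s>0$ and Theorem A applies with $\tau=n$. Case (ii) is the
Pick theorem for the Drury-Arveson space \cite{AgMc}. Case (iii) is classical,
and we recall the argument of \cite{Sa}. By normal families we may assume that
$Z$ is finite. Let $B$ be its Blaschke product, and let $\varphi$ be a
polynomial which extends $a$. Then
$$\operatorname{dist}(\varphi,BH^\infty)=
\sup_{\|h\|_{H^1}\leq1}\Big|\int\varphi\overline Bzh\Big|.$$
Factoring $h=fg$, with $f$ and $g$ in the unit balls of $H^p$ and $H^{p'}$, we
see that this is at most $\|a\|_{\Mult(H^p|_Z)}$.

Conversely, assume that $X$ has the Pick property and that $n-sp\geq1$. If
$n=1$, Proposition \ref{disc} leaves only cases (ii) and (iii). Let $n\geq2$.
The restriction of both $H_s^p$ and $B_s^p$ to the disc $\B^1\times\{0\}$ is
$Y=B_t^p(\B^1)$, where $t=s-(n-1)/p\leq0$. This is the restriction theorem for
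Hardy and Bergman spaces, combined with the fact that $(I+R)^s$ commutes with
restriction (see Section 7.2 of \cite{Ru} and \cite{BeBu}). Multipliers of $X$
restrict to multipliers of $Y$, and $Y|_Z=X|_Z$ for subsets $Z$ of the disc. So
$Y$ has the Pick property. Proposition \ref{disc} gives $t=0$ and $p=2$, which
is case (ii).
\end{pf}

\end{document}
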